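\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsfonts, amsthm}
\title{Expansion and Sieving in $SL_2(\mathbb{F}_p[t])$ for All Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bO}{\overline{\mathcal{O}}}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime. We prove that the congruence quotients of a finitely generated non-elementary subgroup of $SL_2(\F_p[t])$, taken modulo all non-zero polynomials, form an expander family. The same holds over any ring of $S$-integers in a global function field of characteristic $p$. Earlier results required square-free moduli, with restrictions on the irreducible factors. As applications we obtain a spectral gap in $SL_2(\F_p[[t]])$, and show that random walks escape from the set of squares exponentially fast.
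\end{abstract}

\section{Introduction}

Superstrong approximation is the principle that the congruence quotients of a Zariski-dense subgroup of a semisimple group should be expanders. In characteristic zero it was proved for $SL_2(\mathbb{Z})$ and prime moduli by Bourgain and Gamburd \cite{BoGa}, for perfect groups and square-free moduli by Salehi Golsefidy and Varj\'u \cite{SGV}, and for $SL_d(\mathbb{Z})$ and all moduli by Bourgain and Varj\'u \cite{BoVa}.

Much less is known in positive characteristic. The results of Bradford \cite{Bra} and of Longo and Salehi Golsefidy \cite{LoSG} apply to square-free moduli chosen so that the quotient ring has no large proper subrings. Becker and Breuillard \cite{BeBr} have recently pointed out that even the case of all prime ideals is open. Here we remove every restriction on the modulus for $SL_2$ in odd characteristic.

\subsection{Statement of Results}

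Throughout, $p$ is an odd prime, $L$ is a global function field of characteristic $p$, and $\cO$ is the ring of elements of $L$ which are regular outside a fixed finite non-empty set of places. The basic example is $\cO=\F_p[t]$. We call a subgroup of $SL_2(L)$ \emph{non-elementary} if it is Zariski-dense, or equivalently not virtually soluble. For an ideal $\fb$ of $\cO$, reduction modulo $\fb$ is denoted by $\pi_\fb$. The uniform probability measure on a finite set $S$ is $\mu_S$, and $\mu_S^{(l)}$ is its $l$-fold convolution.

We begin with an application to random walks.

\begin{thm}\label{squares}
Suppose that the finite symmetric set $S\subseteq SL_2(\F_p[t])$ generates a non-elementary subgroup. Then there are $C_1,C_2>0$ such that for all $l$,
\[
\mu_S^{(l)}\big(\{h^2: h\in SL_2(\F_p[t])\}\big)\leq C_1e^{-C_2l}.
\]
\end{thm}

The bound in \cite[Theorem 1.2]{Bra} is $C_1e^{-C_2\sqrt{l/\log l}}$. Bradford observed that exponential decay would follow from expansion modulo products of two irreducibles of equal degree. That is a special case of our main result.

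\begin{thm}\label{main}
Suppose that the finite symmetric set $S\subseteq SL_2(\cO)$ generates a non-elementary subgroup $\Gamma$. Then there is $\epsilon>0$ such that, for every non-zero ideal $\fb$ of $\cO$, the pair $(\pi_\fb(\Gamma),\pi_\fb(S))$ is a one-sided $\epsilon$-expander. It is a two-sided $\epsilon$-expander whenever its Cayley graph is not bipartite.
\end{thm}

The closest earlier results are the following.
\begin{itemize}
\item[(i)] Bradford \cite[Theorem 1.7]{Bra} treats $SL_2(\F_p[t])$ modulo $f$, where either $f$ is irreducible and its degree has no small prime factor, or $f$ is a product of irreducibles of distinct large prime degrees.
\item[(ii)] Longo and Salehi Golsefidy \cite{LoSG} allow square-free $f$ whose irreducible factors have distinct degrees with no small prime factor. They assume that $p>5$ and that the adjoint traces generate $\F_p(t)$.
\item[(iii)] Becker and Breuillard \cite[Section 1, Remark (g)]{BeBr} note that their method reaches prime ideals of prime degree, or most prime ideals.
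\end{itemize}
Items (ii) and (iii) also cover groups of higher rank, which we do not consider. For $SL_2$, Theorem \ref{main} allows irreducible factors of any degree, repeated degrees and repeated factors, and makes no assumption on traces. Its irreducible case answers \cite[Question 1.18]{Bra}, once bipartite graphs are set aside. The case of repeated factors gives:

\begin{coroll}\label{local}
Let $\Gamma$ be as in Theorem \ref{main}, and let $G$ be its closure in $SL_2(\widehat{\cO})$, where $\widehat{\cO}$ is the profinite completion of $\cO$ or its completion at one prime. Then the translation action of $\Gamma$ on $G$ has a spectral gap. In particular this holds for the closure in $SL_2(\F_p[[t]])$ when $\cO=\F_p[t]$.
\end{coroll}

This is immediate, as functions on congruence quotients are dense in $L^2(G)$.

\subsection{Expanders}

Let $\pi:\Gamma\to G$ be a surjection onto a finite group, and let $\mu_S$ act by convolution on the functions of mean zero on $G$. The pair $(G,\pi(S))$ is a \emph{one-sided $\epsilon$-expander} if all eigenvalues of this operator are at most $1-\epsilon$. It is a \emph{two-sided $\epsilon$-expander} if their absolute values are at most $1-\epsilon$. In the second case
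\begin{equation}\label{mixing}
\big|\mu_S^{(l)}(\pi^{-1}(g))-|G|^{-1}\big|\leq(1-\epsilon)^l\qquad(g\in G).
\end{equation}

A \emph{congruence representation} of $\Gamma$ is a unitary representation which factors through some $\pi_\fb$ with $\fb\neq0$. We say that $\Gamma$ \emph{has a gap} if the one-sided conclusion of Theorem \ref{main} holds.

\begin{lem}\label{basics}
Having a gap does not depend on $S$. If a normal subgroup $\Gamma_1$ of finite index has a gap, then so does $\Gamma$. If $\langle S\cdot S\rangle$ has a gap, then the two-sided conclusion of Theorem \ref{main} holds for $S$.
\end{lem}

\begin{proof}
For a unit vector $v$ in a unitary representation $\rho$,
\begin{equation}\label{dirichlet}
1-\langle\rho(\mu_S)v,v\rangle=\frac{1}{2|S|}\sum_{s\in S}\|\rho(s)v-v\|^2.
\end{equation}
So a gap means that $\max_{s\in S}\|\rho(s)v-v\|$ is bounded below, over all congruence representations without invariant vectors. This condition is independent of $S$. An irreducible representation of $\Gamma$ either has no $\Gamma_1$-invariant vector or is one of the finitely many irreducible representations of $\Gamma/\Gamma_1$, which gives the second claim. Finally, if the Cayley graph is not bipartite then $\langle S\cdot S\rangle$ maps onto $\pi_\fb(\Gamma)$, and the analogue of (\ref{dirichlet}) for $\mu_S^{(2)}$ bounds the squares of the eigenvalues away from $1$.
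\end{proof}

\subsection{The Bourgain-Gamburd Machine}

We follow the scheme of \cite{BoGa}. A lower bound for dimensions of representations, used as by Sarnak and Xue \cite{SaXu}, shows that in the absence of a gap the random walk stops spreading before it fills the group. It must then concentrate on an approximate subgroup. Here a \emph{$\kappa$-approximate subgroup} is a symmetric set $H\ni1$ such that $\kappa$ translates of $H$ cover $HH$. We use the weighted Balog-Szemer\'edi-Gowers Theorem (see \cite[Chapter 4]{Tao}).

\begin{thm}\label{BSG}
There is an absolute constant $C$ with the following property. Let $\nu$ be a symmetric probability measure on a finite group, and suppose $\|\nu*\nu\|_2\geq\kappa^{-1}\|\nu\|_2$ with $\kappa\geq2$. Then there are a $\kappa^C$-approximate subgroup $H$ and an element $x$ such that $|H|\leq\kappa^C\|\nu\|_2^{-2}$ and $\nu(xH)\geq\kappa^{-C}$.
\end{thm}

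The usual next step is a product theorem in the finite quotient, followed by escape from its subgroups. For general $f$ both are hampered by the many subrings of $\F_p[t]/(f)$, and we proceed differently. From the traces of the approximate subgroup we build an $\F_p$-subspace $W$ of the quotient ring which is almost invariant under multiplication by the squares of those traces. We then lift the traces to the function field. There they form an exponentially large set of functions of small degree which generates the whole trace field. A sum-product theorem (Proposition \ref{sumproduct}) shows that almost invariance under such a set forces almost invariance under the entire ring. It follows that $W$, and with it the approximate subgroup, is nearly as large as possible.

Several ideas are borrowed. Counting traces through centralisers, and using the identity $\tr(a)\tr(c)=\tr(ac)+\tr(ac^{-1})$ to reach a sum-product problem, come from Helfgott \cite{Hel}. Lemma \ref{centralisers} is an inequality of Larsen-Pink type \cite{LaPi}, proved here in the presence of zero divisors. The sum-product theorem rests on the results quoted in Theorem \ref{tools}, among them the polynomial Freiman-Ruzsa Theorem.

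\subsection{Further Questions and Structure of the Paper}

The proof is by contradiction, and we do not compute $\epsilon$. We leave open the cases of characteristic two and of higher rank. Proposition \ref{sumproduct} does not involve the group, and may be useful for the latter. We also do not address \cite[Question 1.17]{Bra}, on generating sets of large girth which do not come from a fixed global group.

Section \ref{reduction} deduces Theorem \ref{main} from two Propositions. The first is proved in Section \ref{qrsection}, and the second in Sections \ref{escapesection} to \ref{endsection}. Theorem \ref{squares} is proved in Section \ref{sieve}.

\section{Constructing the Expanders}

Logarithms are to base $p$. Dimensions and degrees of divisors are taken over $\F_p$ unless stated otherwise, and the degree of an ideal is the logarithm of its index. The height $\hgt(x)$ of a function is the degree of its divisor of poles. Thus $\log|\cO/x\cO|\leq\hgt(x)$ for non-zero $x\in\cO$. A polynomial over $\F_p$ of degree $d$, evaluated at entries of words of length at most $l$ in $S$, has height $O(dl)$. We often use the divisor bound: an ideal of degree $n$ is contained in only $p^{o(n)}$ ideals.

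Most arguments concern a sequence of ideals, whose index we suppress, and we discard initial terms freely. Bounds $O(\cdot)$ and $o(\cdot)$ refer to this sequence and are uniform in the elements and ideals being quantified over.

\subsection{Reduction to Approximate Subgroups}\label{reduction}

For $g\in SL_2$ put $\chi(g)=\tr\Ad(g)=\tr(g)^2-1$. The \emph{trace field} $K_\Lambda$ of $\Lambda\leq SL_2(L)$ is the field generated by $\chi(\Lambda)$. For a subfield $K'\subseteq L$, a \emph{$K'$-form} is a four-dimensional $K'$-subalgebra of $\M_2(L)$ which spans $\M_2(L)$ over $L$. It is a quaternion algebra, with reduced trace $\tr$ and reduced norm $\det$. The next Lemma is the usual construction of the invariant quaternion algebra (compare \cite[Chapter 3]{MaRe}).

\begin{lem}\label{forms}
A non-elementary subgroup $\Lambda$ normalises a $K'$-form if and only if $K_\Lambda\subseteq K'$. This form is unique: it is the $K'$-span of the elements $\hat g=\tr(g)g$, for $g\in\Lambda$.
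\end{lem}

\begin{proof}
Suppose $g$ normalises a $K'$-form $Q$. By the Skolem-Noether Theorem $g=cq$ with $c\in L$ and $q\in Q$. Hence $\hat g=\tr(q)q/\det(q)\in Q$, and $\tr(g)^2\in K'$. By density the $\hat g$ span $\M_2(L)$ over $L$. This proves necessity and uniqueness.

Conversely let $K_\Lambda\subseteq K'$. Squaring $\tr(g)\tr(h)-\tr(gh)=\tr(gh^{-1})$ shows that $\tr(\hat g\hat h)\in K'$ for $g,h\in\Lambda$. By density, choose $g_1,\dots,g_4\in\Lambda$ such that the $\hat g_i$ are a basis of $\M_2(L)$ and all $\tr(g_ig_j)\neq0$. The trace form is non-degenerate, so every $\hat g$ lies in the $K'$-span $Q$ of the $\hat g_i$. In particular $1\in Q$. Also $\hat g_i\hat g_j=\tr(\hat g_i\hat g_j)\tr(g_ig_j)^{-2}\,\widehat{g_ig_j}\in Q$. So $Q$ is a $K'$-form normalised by $\Lambda$.
\end{proof}

Let $K=K_\Gamma$. This field is infinite by density, so $L/K$ is finite. Let $Q$ be the $K$-form normalised by $\Gamma$. The subgroup $\Gamma_1$ generated by the squares of $\Gamma$ is normal of finite index, and lies in $Q$ because $g^2=\hat g-1$. The unique $K_{\Gamma_1}$-form normalised by $\Gamma_1$ is normalised by $\Gamma$, so $K_{\Gamma_1}=K$.

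By Lemma \ref{basics} it suffices to prove that every finitely generated non-elementary $\Gamma\leq SL_2(\cO)$ has a gap, and we may pass to $\Gamma_1$. \emph{Until Section \ref{sieve} we therefore assume that $\Gamma\subseteq Q$ and $1\in S$.} Write $\mu=\mu_S$.

Put $R=K\cap\cO$. This is the ring of elements of $K$ regular at all places lying under primes of $\cO$. Let $D_\infty$ be the sum of the finitely many other places of $K$. For a non-zero ideal $\fa$ of $R$ we have $\fa\cO\cap R=\fa$, and we write $\pi_\fa$ for $\pi_{\fa\cO}$. The ring $\cM=R[\Gamma]$ has traces in $R$ and contains a $K$-basis of $Q$. It lies in the $R$-span of the dual basis, so it is an $R$-order in $Q$.

Let $n=\deg\fa$. The group $\pi_\fa(\Gamma)$ is a subquotient of the kernel of $\det:(\cM/\fa\cM)^\times\to(R/\fa)^\times$. The image of this map contains the $p^{n-o(n)}$ squares, so
\begin{equation}\label{order}
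|\pi_\fa(\Gamma)|\leq p^{3n+o(n)}.
\end{equation}

\begin{propn}\label{quasirandom}
There is $c>0$ such that every irreducible congruence representation $\rho$ of $\Gamma$ factors through $\pi_\fa$ for some non-zero ideal $\fa$ of $R$ with $\dim\rho\gg p^{c\deg\fa}$.
\end{propn}

\begin{propn}\label{large}
Consider a sequence of ideals $\fa$ of $R$ with $n=\deg\fa\to\infty$, symmetric sets $1\in A\subseteq\pi_\fa(\Gamma)$, and numbers $1\leq E=o(n)$. Suppose that:
\begin{itemize}
\item[(i)] $|A^k|\leq p^{kE}|A|$ for all $k\geq1$;
\item[(ii)] $\mu^{(2l)}(\pi_\fa^{-1}(A))\geq p^{-E}$ for all $l\leq n$.
\end{itemize}
Then $|A|\geq p^{3n-o(n)}$.
\end{propn}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\Gamma$ has no gap. Then there is a sequence of non-trivial irreducible congruence representations $\rho$ such that $\rho(\mu)$ has an eigenvalue $\lambda\to1$. Choose $\fa$ by Proposition \ref{quasirandom}. Each $\lambda$ is less than $1$, and there are finitely many ideals of each degree, so $n=\deg\fa\to\infty$.

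Let $\nu_l$ be the image of $\mu^{(l)}$ under $\pi_\fa$. Choose integers $h\to\infty$ with $2^h(1-\lambda)\to0$. For $l\leq2^hn$, Plancherel's formula and (\ref{order}) give
\[
1\geq\|\nu_l\|_2^2\geq\frac{\lambda^{2l}\dim\rho}{|\pi_\fa(\Gamma)|}\geq p^{-(3-c)n-o(n)}.
\]
So for some $0\leq j<h$ the measure $\nu=\nu_{2^jn}$ satisfies $\|\nu*\nu\|_2\geq p^{-O(n/h)}\|\nu\|_2$. Theorem \ref{BSG} yields a $p^{o(n)}$-approximate subgroup $H$ with $|H|\leq p^{(3-c)n+o(n)}$ and $\nu(xH)\geq p^{-o(n)}$.

For $l\leq n$, the measure $\nu$ is an average of left translates of $\nu_l$. Hence $\nu_l(yH)\geq\nu(xH)$ for some $y$, and by symmetry $\nu_{2l}(H^2)\geq\nu(xH)^2$. Thus $A=H^2$ satisfies the hypotheses of Proposition \ref{large} but not its conclusion.
\end{proof}

\subsection{Quasirandomness}\label{qrsection}

For a prime $\fp$ of $R$, let $G_\fp=G_\fp(0)$ be the group of elements of determinant one in the completion $\cM_\fp$. For $j\geq1$ let $G_\fp(j)=G_\fp\cap(1+\fp^j\cM_\fp)$. We need the following case of strong approximation.

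\begin{thm}[Pink \cite{Pink}]\label{pink}
The closure of $\Gamma$ in $\prod_\fp G_\fp$ is open.
\end{thm}

Pink's theorem applies to a finitely generated Zariski-dense subgroup, away from the places where it is unbounded, under a minimality hypothesis on the field and the group. That hypothesis holds here because the adjoint traces generate $K$, and type $A_1$ has no non-standard isogenies in odd characteristic.

So the closure contains $U=\prod_\fp G_\fp(j_\fp)$, where almost all $j_\fp$ are zero. Call $\fp$ \emph{good} if $j_\fp=0$, $\cM_\fp\cong\M_2(R_\fp)$ and $|R/\fp|\geq5$. All but finitely many primes are good.

\begin{proof}[Proof of Proposition \ref{quasirandom}]
The representation $\rho$ extends continuously to the closure of $\Gamma$. Let $\bigotimes\rho_\fp$ be an irreducible constituent of $\rho|_U$. Let $e_\fp\geq j_\fp$ be minimal such that $\rho_\fp$ is trivial on $G_\fp(e_\fp)$, and put $\fc=\prod\fp^{e_\fp}$. The normal subgroup $\prod G_\fp(e_\fp)$ fixes a non-zero vector of $\rho$, so $\rho$ is trivial on $\Gamma\cap(1+\fc\cM)$.

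Fix a non-zero $d\in R$ with $d\cM^\vee\subseteq\cM$, where $\cM^\vee$ is the dual lattice for the trace form. If $\pi_{d\fc}(g)=1$ then $\tr((g-1)\cM)\subseteq d\fc$, so $g-1\in\fc\cM$. Thus $\rho$ factors through $\pi_{d\fc}$. It remains to bound $\dim\rho_\fp$ from below. Write $e=e_\fp$, $q=|R/\fp|$ and $G(j)=G_\fp(j)$, and let $\varpi$ be a uniformiser.

Suppose $\fp$ is good and $e\geq1$. The group $G(e-1)/G(e)$ is generated by conjugates of the upper unipotent matrices with corner entry in $\fp^{e-1}$. So the restriction of $\rho_\fp$ to the upper unipotent group contains a character of $R/\fp^e$ which is non-trivial on $\fp^{e-1}$. Its orbit under the diagonal group has size $(q-1)q^{e-1}/2$. Hence $\dim\rho_\fp\geq q^{e/3}$.

For each of the remaining primes it is enough to show $\log\dim\rho_\fp\gg_\fp e$ for large $e$. Let $\fg$ be the trace-zero part of $\cM_\fp$. As $\mathfrak{sl}_2$ is perfect, the additive span of $[\fg,\fg]$ contains $\varpi^{b-1}\fg$ for some $b\geq1$. For $r\geq1$, the elements of $G(r)$ are
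\[
u_r(X)=(1-\varpi^{2r}\det X)^{1/2}+\varpi^rX\qquad(X\in\fg).
\]
With $k=\lfloor e/2\rfloor$, this identifies $G(e-k)/G(e)$ with $\fg/\varpi^k\fg$, compatibly with conjugation. So $\rho_\fp$ contains a character $\psi$ of $\fg/\varpi^k\fg$ which is non-trivial on $\varpi^{k-1}\fg$. Then $\dim\rho_\fp$ is at least the index of the stabiliser $Z$ of $\psi$ in $G(j_\fp)$.

Let $\max(b,j_\fp)\leq r\leq k-b$. Conjugation by $u_r(X)$ moves $\varpi^{k-b-r}Y$ by $\varpi^{k-b}[X,Y]$ modulo $\varpi^k\fg$. So $G(r)$ does not fix the restriction of $\psi$ to $\varpi^{k-b-r}\fg$, whereas $G(r+b)$ does. Therefore $Z\cap G(r)$ does not map onto $G(r)/G(r+b)$. Letting $r$ increase in steps of $b$, we find that $Z$ has index at least $2^{k/b-O_\fp(1)}$.
\end{proof}

\subsection{Escape from Subgroups}\label{escapesection}

We only need to escape from subgroups of $\Gamma$ itself.

\begin{lem}\label{escape}
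There is $\theta<1$ such that $\mu^{(l)}(\Lambda)\leq\theta^l$ for all $l$ and for every $\Lambda\leq\Gamma$ which is elementary or has $K_\Lambda\neq K$.
\end{lem}

\begin{proof}
By the Tits alternative and Kesten's Theorem, $\mu$ has norm $\theta_0<1$ on $l^2(\Gamma)$. If $\Gamma$ acts on a set $\Omega$ with amenable stabilisers, then $l^2(\Omega)$ is weakly contained in $l^2(\Gamma)$, and the same bound holds there. Elementary subgroups are amenable, so taking $\Omega=\Gamma/\Lambda$ deals with them.

Now let $\Lambda$ be non-elementary with $K'=K_\Lambda\neq K$, and let $\Omega$ be the set of $K'$-forms. By Lemma \ref{forms}, $\Lambda$ fixes a point of $\Omega$, $\Gamma$ fixes none, and the stabiliser of two distinct points is elementary.

Let $\xi\in l^2(\Omega)$ be a unit vector moved at most $\eta$ by each element of $S$. The restriction $\zeta$ of $\xi\otimes\xi$ to the complement of the diagonal in $\Omega^2$ is moved at most $2\eta$. Hence $\|\zeta\|\leq2\eta/(1-\theta_0)$. Now
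\[
\max_x|\xi(x)|^2\geq\sum_x|\xi(x)|^4=1-\|\zeta\|^2.
\]
If $\eta$ is small in terms of $\theta_0$, the point at which the maximum is attained must be fixed by $S$, which is impossible. By (\ref{dirichlet}), and since $1\in S$, the norm of $\mu$ on $l^2(\Omega)$ is at most some $\theta<1$ depending only on $\theta_0$ and $|S|$. Apply this to the indicator function of the point fixed by $\Lambda$.
\end{proof}

In the setting of Proposition \ref{large}, define $B(l)=S^{2l}\cap\pi_\fa^{-1}(A)$ for $l\leq n$. This set is symmetric and contains $1$. As $\mu^{(2l)}$ is largest at the identity, Lemma \ref{escape} gives:

\begin{coroll}\label{lifts}
We have $|B(l)|\geq p^{-E}\theta^{-2l}$. If $\theta^{2l}<p^{-E}$, then $B(l)$ generates a non-elementary subgroup with trace field $K$.
\end{coroll}

\subsection{A Sum-Product Theorem}

Let $W$ be an $\F_p$-subspace of $R/\fa$. For $x$ in $R$ or $R/\fa$, put
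\[
N(x)=N_W(x)=\dim\,(W+xW)/W.
\]
Then $N(1)=0$, and
\begin{gather}
N(x\pm y)\leq N(x)+N(y),\qquad N(xy)\leq N(x)+N(y),\label{ring}\\
N(x)\leq N(c)+N(cx)+\deg(cR+\fa).\label{divide}
\end{gather}
For the product, use $W+xyW\subseteq W+x(W+yW)$. For (\ref{divide}), multiplication by $c$ maps $W+xW$ into $W+cW+cxW$, and its kernel on $R/\fa$ has dimension $\deg(cR+\fa)$. Let $\cL(D)$ denote the Riemann-Roch space of a divisor $D$ of $K$.

\begin{propn}\label{sumproduct}
Consider a sequence of ideals $\fa$ of degree $n$, subspaces $W\leq R/\fa$, integers $l\to\infty$ and sets $T\subseteq\cL(lD_\infty)$. Suppose that:
\begin{itemize}
\item[(i)] $l=o(n)$, and only $p^{o(l)}$ ideals of $R$ contain $\fa$;
\item[(ii)] $\log|T|\gg l$, and $T$ generates the field $K$;
\item[(iii)] $N=o(l)$ on $T$.
\end{itemize}
Then $N=o(n)$ on $R$.
\end{propn}

We shall use four known results.

\begin{thm}\label{tools}
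\begin{itemize}
\item[(i)] \emph{(Gowers, Green, Manners and Tao \cite{GGMT})} A finite non-empty subset $Y$ of an $\F_p$-vector space with $|Y+Y|\leq\kappa|Y|$ is covered by $(2\kappa)^{O_p(1)}$ cosets of a subspace of size at most $|Y|$.
\item[(ii)] \emph{(Cohen and Moshkovitz \cite{CoMo})} Suppose that a bilinear map $\beta:V_1\times V_2\to V_3$ of finite $\F_p$-vector spaces vanishes on a proportion at least $p^{-r}$ of all pairs. Then $\beta(v,\cdot)$ has rank $O(r)$ for all $v$ in some subspace of codimension $O(r)$.
\item[(iii)] \emph{(Hou, Leung and Xiang \cite{HLX}; Bachoc, Serra and Z\'emor \cite{BSZ})} Let $K/K_0$ be a field extension, let $Y_1,Y_2\subseteq K$ be non-zero finite-dimensional $K_0$-subspaces, and let $Y_1Y_2$ be the span of their products. Let $H$ be the field of $x\in K$ with $xY_1Y_2\subseteq Y_1Y_2$. Then, over $K_0$, $\dim Y_1Y_2\geq\dim Y_1+\dim Y_2-\dim H$.
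\item[(iv)] \emph{(Dvir, Kopparty, Saraf and Sudan \cite{DKSS})} For a non-zero polynomial of degree $r$ in $s$ variables over a field containing $\F_p$, the average order of vanishing at the points of $\F_p^s$ is at most $r/p$.
\end{itemize}
\end{thm}

Part (ii) restates \cite[Theorem 1]{CoMo}. The trilinear form attached to $\beta$ has analytic rank at most $r$, hence slice rank $O(r)$. One takes the common kernel of the linear forms on $V_1$ which occur in a slice decomposition.

\begin{proof}[Proof of Proposition \ref{sumproduct}]
\emph{Step 1: a large subspace on which $N=o(l)$.} Choose integers $h\to\infty$ so slowly that $2^h\max_TN=o(l)$. Let $T_j$ be the sum of $2^j$ copies of $T$. These sets lie in $\cL(lD_\infty)$, which has size $p^{O(l)}$. Hence $|T_j+T_j|\leq p^{o(l)}|T_j|$ for some $j<h$.

By Theorem \ref{tools} (i), there is $V_1\leq\cL(lD_\infty)$ with $|V_1|\leq|T_j|$, one of whose cosets contains $p^{-o(l)}|T_j|$ elements of $T_j$. So $\dim V_1\gg l$. Taking differences, $N=o(l)$ on a proportion $p^{-o(l)}$ of $V_1$. The proportion of pairs on which multiplication $V_1\times W\to(R/\fa)/W$ vanishes is the average of $p^{-N(v)}$, which is at least $p^{-o(l)}$. By Theorem \ref{tools} (ii), there is $V\leq V_1$ with $\dim V\gg l$ and $N=o(l)$ on $V$.

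\emph{Step 2: a rational subfield.} At most $(k+1)^{O(1)}p^{k+O(1)}$ elements of $R$ have height at most $k$. So $V$ contains an element $g$ of height $d\asymp l$. Let $P$ and $P_0$ be its divisors of poles and zeros. Put $K_0=\F_p(g)$, so that $[K:K_0]=d$. Let $V_0$ be the $K_0$-span of $V$, and let $r_0=\dim_{K_0}V_0$. We claim that $r_0\gg d$.

Set $M_j=V_0\cap\cL(lD_\infty-jP_0)$. Then $V\subseteq M_0$, and $M_j=0$ for some $j=O(1)$. Any $r_0+1$ elements $y_i\in M_j$ satisfy a relation $\sum f_i(g)y_i=0$, where the $f_i$ are polynomials over $\F_p$ not all vanishing at $0$. Comparing valuations at the zeros of $g$ gives $\sum f_i(0)y_i\in M_{j+1}$. So $\dim M_j/M_{j+1}\leq r_0$, and the claim follows.

The field generated by $V$ contains $V_0$, so it has bounded index in $K$. We enlarge $V$ by adjoining $1$ and boundedly many elements of $T$, so that it generates $K$, and redefine $V_0$ and $r_0$ accordingly. The properties above persist.

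\emph{Step 3: filling most of $K$ over $K_0$.} In this step dimensions are over $K_0$. Let $V_0\subseteq Y\subseteq K$ be a $K_0$-subspace. We claim that some $v\in V$ satisfies
\begin{equation}\label{growth}
\dim\,(Y+vY)/Y\geq\tfrac12\min(d-\dim Y,\ r_0/4).
\end{equation}
For $v\in V_0$, let $\phi_v:Y\to K/Y$ be induced by multiplication by $v$. Choose $w\in V_0$ such that $\phi_w$ has the largest possible rank $r$, and let $Y'=\ker\phi_w$. As in the argument of Flanders \cite{Fla}, $\phi_v(Y')\subseteq\phi_w(Y)$ for all $v\in V_0$. Indeed otherwise $\phi_w+c\phi_v$ would have rank greater than $r$ for all but finitely many $c\in K_0$. Thus $V_0Y'\subseteq Y+wY$.

Suppose that $r<\min(d-\dim Y,r_0/4)$. Then $Y'\neq0$ and $V_0Y'\neq K$, so the stabiliser $H$ of $V_0Y'$ is a proper subfield of $K$. Since $V_0$ contains $1$ and generates $K$, we have $\dim HV_0\geq2\dim H$. Theorem \ref{tools} (iii), applied to $HV_0$ and $Y'$, gives
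\[
\dim Y+r\geq\dim V_0Y'\geq\dim Y'+\tfrac12\dim HV_0\geq\dim Y-r+r_0/2.
\]
This contradicts $r<r_0/4$. So $r\geq\min(d-\dim Y,r_0/4)$.

Now let $v_1,\dots,v_s$ be an $\F_p$-basis of $V$. Some $r\times r$ minor of $\sum x_i\phi_{v_i}$ is a non-zero polynomial of degree $r$ in the $x_i$. At a point where the rank is $r'$, it vanishes to order at least $r-r'$. By Theorem \ref{tools} (iv), the rank is at least $r-r/p$ at some point of $\F_p^s$. This proves (\ref{growth}).

Fix $0<\eta<1/7$. Start from $U=V$, and repeatedly replace $U$ by $U+vU$, where $v$ is given by (\ref{growth}) for $Y=K_0U$. After $O_\eta(1)$ steps we obtain an $\F_p$-subspace
\[
U\leq\cL(klD_\infty),\qquad k=O_\eta(1),\qquad\dim_{K_0}K_0U\geq(1-\eta)d.
\]
By (\ref{ring}), $N=o(l)$ on $U$.

\emph{Step 4: a full Riemann-Roch space.} Dimensions are again over $\F_p$. Fix $m\geq2$, large in terms of $\eta$, and let $U'=\sum_{j=0}^{2m-1}g^jU$. Then $N=o(l)$ on $U'$, and $\dim U'\geq2m(1-\eta)d$. Also $U'$ lies in $\cL(2mP+klD_\infty)$, which has dimension $2md+O_\eta(d)$. So for large $m$ its codimension there is at most $3\eta md$.

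Let $x\in\cL(mP)$. The $c\in\cL(mP)$ for which both $c$ and $cx$ lie in $U'$ form a space of dimension at least $(1-6\eta)md-O(1)$. An ideal of degree greater than $7\eta md$ meets $\cL(mP)$ in a space of dimension at most $(1-7\eta)md+O(1)$. Only $p^{o(l)}$ ideals contain $\fa$, so one of our elements $c$ has $\deg(cR+\fa)\leq7\eta md$. By (\ref{divide}),
\begin{equation}\label{onRR}
N(x)\leq8\eta md\qquad\text{for all }x\in\cL(mP).
\end{equation}

\emph{Step 5: the whole ring.} For $a\geq1$ we have Castelnuovo's identity
\[
\cL((a+m-1)P)=\cL(aP)+g^{a-1}\cL(mP).
\]
Indeed the two summands meet in $\cL(aP-(a-1)P_0)$. All four divisors have degree at least $d$, which is large, so the dimensions agree by Riemann-Roch.

Let $i=\lceil n/((m-1)d)\rceil$. By Riemann-Roch again, $\cL((1+i(m-1))P)$ maps onto $R/\fa$. So every class modulo $\fa$ has a representative $x=\sum_{j<i}g^{j(m-1)}x_j$ with $x_j\in\cL(mP)$. Evaluate this by Horner's rule. By (\ref{ring}) and (\ref{onRR}),
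\[
N(x)\leq i\big(8\eta md+(m-1)N(g)\big)\leq(16\eta+o(1))n.
\]
Since $\eta$ was arbitrary, the proof is complete.
\end{proof}

\subsection{Counting Traces}

We now work under the hypotheses of Proposition \ref{large}. Let $\bO=\cO/\fa\cO$. This ring contains $R/\fa$ and has size $p^{O(n)}$. It is a product of $\omega=o(n)$ local rings, in each of which the ideals form a chain. We measure how far $x\in\bO$ is from being a unit by
\[
\delta(x)=\log|\bO/x\bO|=\log|\mathrm{Ann}(x)|.
\]
Then $\delta(x)\leq\delta(xy)\leq\delta(x)+\delta(y)$, and $\delta(x)\leq\hgt(x)$ for non-zero $x\in\cO$.

Put $\Delta(g)=\tr(g)^2-4$. Let $J(v_1,v_2,v_3,v_4)$ be the determinant of four $2\times2$ matrices regarded as vectors, and put $\partial(g,g')=J(1,g,g',gg')$. Over an algebraically closed field, $\partial(g,g')=0$ exactly when $g$ and $g'$ have a common eigenvector. Write $Z(g)$ for the centraliser of $g$ in $SL_2(\bO)$.

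\begin{lem}\label{fibres}
Let $v_1,v_2,v_3,z,g,g'\in SL_2(\bO)$.
\begin{itemize}
\item[(i)] At most $2^\omega p^{9\delta(J(v_1,v_2,v_3,z))}$ elements $z'\in SL_2(\bO)$ satisfy $\tr(z'v_i^{-1})=\tr(zv_i^{-1})$ for $i=1,2,3$.
\item[(ii)] $|Z(g)\cap Z(g')|\leq2^\omega p^{4\delta(\partial(g,g'))}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The polar form $\langle\cdot,\cdot\rangle$ of $\det$ is unimodular, and $\langle z,v\rangle=\tr(zv^{-1})$ for $v\in SL_2$. Write $J(z)=J(v_1,v_2,v_3,z)$ and $s=\delta(J(z))$. For a solution $z'$, the Gram matrices of $(v_1,v_2,v_3,z)$ and $(v_1,v_2,v_3,z')$ agree. So $J(z')^2=J(z)^2$, and $\delta(J(z'))\leq2s$. In each local factor one of $J(z')\pm J(z)$ divides $2J(z)$, so $J(z)$ annihilates the other. Hence $J(z')$ takes at most $2^\omega p^s$ values.

Suppose two solutions satisfy $J(z')=J(z'')$. Their difference is orthogonal to $v_1,v_2,v_3$ and $z'+z''$, so $2J(z')(z'-z'')=0$. Each value of $J$ is therefore taken by at most $p^{8s}$ solutions.

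(ii) The span of $1,g,g',gg'$ contains $\partial(g,g')\M_2(\bO)$. So an element of $Z(g)\cap Z(g')$ is congruent modulo $\mathrm{Ann}(\partial(g,g'))$ to a scalar of square one. There are at most $2^\omega$ such scalars.
\end{proof}

Next we construct a small set of auxiliary elements in general position. Let $\mathcal{P}$ be the space of functions on $SL_2\times SL_2$ given by polynomials over $\F_p$ of degree at most $20$. Fix a basis $P_1,\dots,P_M$ of $\mathcal{P}$.

By Corollary \ref{lifts}, $B_0=B(l_0)$ generates a non-elementary subgroup for some $l_0=O(E)$. Any non-zero function on $SL_2\times SL_2$ over $L$ of degree at most $e$ is then non-zero at some point of $(B_0\times B_0)^k$, with $k=O_e(1)$. This is escape from subvarieties, as in \cite{EMO}. To see it, consider the spaces of functions of degree at most $e$ vanishing on $(B_0\times B_0)^k$. They decrease strictly with $k$ until they become invariant under translation by $B_0\times B_0$, and then they are zero by density.

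For fixed $m\geq M$, we can now choose pairs $(\sigma_j,\sigma_j')\in(B_0\times B_0)^k$ for $1\leq j\leq m$, with $k=O_m(1)$, such that evaluations at any $M$ of them are linearly independent on $\mathcal{P}\otimes L$. Choose them in turn. For each set of at most $M-1$ earlier pairs, take a non-zero element of $\mathcal{P}\otimes L$ vanishing on it, and let the next pair avoid the zeros of the product of these functions. Let $D\in\cO$ be the product of the determinants $\det(P_i(\sigma_j,\sigma'_j))$, one for each set of $M$ indices $j$. Then $D\neq0$ and $\hgt(D)=O_m(E)$.

Now let $m\to\infty$ so slowly that $kE=o(n)$ and $\hgt(D)=o(n)$. Then the $\sigma_j,\sigma_j'$ have word length $o(n)$. Replacing $A$ by $A^k$ and $E$ by $kE$ preserves the hypotheses of Proposition \ref{large}, and multiplies $|A|$ by $p^{o(n)}$. So we may assume that the reductions of the $\sigma_j,\sigma_j'$ lie in $A$. We denote these reductions by the same letters. Put $\alpha=\log|A|$.

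\begin{lem}\label{generic}
Fix regular functions $F(x,x',y)$ on $SL_2^2\times SL_2^r$ and $F_0(y)$ on $SL_2^r$, defined over $\F_p$, with $F$ of degree at most $20$ in $(x,x')$. Suppose that $F(\cdot,\cdot,y)$ is not identically zero for any $y\in SL_2(\overline{\F}_p)^r$ with $F_0(y)\neq0$. Then for $y\in SL_2(\bO)^r$,
\[
\frac1m\sum_{j=1}^m\delta(F(\sigma_j,\sigma_j',y))\leq O(\delta(F_0(y)))+o(n).
\]
\end{lem}

\begin{proof}
Write $F=\sum c_i(y)P_i(x,x')$. By the Nullstellensatz, a fixed power $F_0^e$ lies in the ideal generated by the $c_i$. By Cramer's rule, $DF_0(y)^e$ lies in the ideal of $\bO$ generated by any $M$ of the values $F(\sigma_j,\sigma_j',y)$. So in each local factor, fewer than $M$ of these values fail to divide $DF_0(y)^e$. Summing over the local factors, the average is at most $\delta(DF_0(y)^e)+(M/m)\log|\bO|$.
\end{proof}

Define $X(s)=\{\tr(h):h\in A^{40},\ \delta(\Delta(h))\leq s\}\subseteq R/\fa$.

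\begin{lem}\label{centralisers}
Let $s=o(n)$. Every $h\in SL_2(\bO)$ with $\delta(\Delta(h))\leq s$ has at least $p^{2\alpha/3-o(n)}$ distinct conjugates $aha^{-1}$ with $a\in A$. Consequently $|X(s)|\leq p^{\alpha/3+o(n)}$.
\end{lem}

\begin{proof}
Let $Z=A^2\cap Z(h)$. There are at least $|A|/|Z|$ conjugates, so we must show that $|Z|^3\leq p^{\alpha+o(n)}$. Put
\[
w=x^{-1}hx,\qquad v=x'hx'^{-1},\qquad z=uvu^{-1},
\]
and let $F(x,x',h,u)=J(1,h,w,z)\,\partial(h,v)\,\partial(w,z)$.

Over $\overline{\F}_p$, fix $u$ and $h$ with $\Delta(h)\neq0$. Then $(w,z)$ ranges over all pairs of conjugates of $h$. These conjugates span $\M_2$ together with $1$, and a generic conjugate shares no eigenvector with $h$. So none of the three factors vanishes identically, and Lemma \ref{generic} applies with $F_0=\Delta(h)$. Averaging over $u\in Z$, we find an index $j$ and a set $Z'\subseteq Z$ with $|Z'|\geq|Z|/2$, such that $\delta(F(\sigma_j,\sigma_j',h,u))=o(n)$ for $u\in Z'$. Take $(x,x')=(\sigma_j,\sigma_j')$ and consider
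\[
Z\times Z'\times Z\to A^8,\qquad(u_1,u,u_2)\mapsto y=u_1xux'u_2.
\]

We bound the fibres. We have $yhy^{-1}=u_1xzx^{-1}u_1^{-1}$, and
\[
\tr(z)=\tr(h),\qquad\tr(zh^{-1})=\tr(vh^{-1}),\qquad\tr(zw^{-1})=\tr(yhy^{-1}h^{-1}).
\]
So by Lemma \ref{fibres} (i), $y$ leaves $p^{o(n)}$ choices for $z$. Given $z$, the element $u$ lies in one coset of $Z(h)\cap Z(v)$. The element $u_1$ lies in one coset of $Z(h)\cap Z(xzx^{-1})$, which is conjugate to $Z(w)\cap Z(z)$. By Lemma \ref{fibres} (ii) there are $p^{o(n)}$ choices for each, and then $u_2$ is determined. Hence $|Z|^3\leq p^{o(n)}|A^8|\leq p^{\alpha+o(n)}$.

For the last assertion, each element of $X(s)$ is the trace of at least $p^{2\alpha/3-o(n)}$ elements of $A^{42}$.
\end{proof}

\begin{lem}\label{pairs}
Let $A'\subseteq A^4$ be non-empty, with $\delta(\Delta(a))=o(n)$ for $a\in A'$. There is $s=o(n)$ such that, for every $b\in A^{17}$, all but $o(m)$ indices $j$ have the following property. Put $c=b\sigma_j$. Then $\delta(\tr c)\leq s$, and there is $A''\subseteq A'$ with $|A''|\geq\frac9{10}|A'|$ such that:
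\begin{itemize}
\item[(i)] $\tr(ac^i)\in X(s)$ for $a\in A''$ and $-1\leq i\leq2$;
\item[(ii)] the fibres of $a\mapsto(\tr(a),\tr(ac))$ on $A''$ have size at most $p^{\alpha/3+o(n)}$.
\end{itemize}
\end{lem}

We call such an index \emph{suitable} for $b$.

\begin{proof}
With $c=bx$, let
\[
F(x,x',a,b)=\tr(c)\,\Delta(ac^{-1})\,\Delta(ac)\,\Delta(ac^2)\,\Delta(ax')\,J(1,c^{-1},x'^{-1},a).
\]
Over $\overline{\F}_p$, no factor vanishes identically in $(x,x')$ if $a$ is not scalar. Apply Lemma \ref{generic} with $F_0=\Delta(a)$. The average of $\delta(F(\sigma_j,\sigma_j',a,b))$ over $j$ and $a\in A'$ is at most $\eta^2n$, where $\eta\to0$ independently of $b$. For all but $\eta m$ indices, the average over $a$ is at most $\eta n$. For such an index let $A''$ be the set on which $\delta(F)\leq10\eta n$.

Take $s$ to be the larger of $10\eta n$ and $\max_{a\in A'}\delta(\Delta(a))$. Then $\delta(\tr c)\leq s$ and (i) holds. For (ii), note that $\tr(a\sigma_j')\in X(s)$. By Lemma \ref{fibres} (i), this trace together with $\tr(a)$ and $\tr(ac)$ leaves $p^{o(n)}$ choices for $a$.
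\end{proof}

\subsection{An Almost Invariant Subspace}\label{endsection}

\begin{propn}\label{subspace}
There is an $\F_p$-subspace $W\leq R/\fa$ such that:
\begin{itemize}
\item[(i)] $\dim W=\alpha/3+o(n)$;
\item[(ii)] $N_W(\chi(b))=o(n)$ for all $b\in\Gamma$ with $\pi_\fa(b)\in A^{17}$;
\item[(iii)] $\deg\fc\leq O(\dim W_\fc)+o(n)$ for every ideal $\fc\supseteq\fa$ of $R$, where $W_\fc$ is the image of $W$ in $R/\fc$.
\end{itemize}
\end{propn}

\begin{proof}
If $x=\tr(a)$, $y=\tr(ac)$ and $\tau=\tr(c)$, then by the Cayley-Hamilton Theorem
\begin{equation}\label{identity}
\tr(ac^{-1})=\tau x-y,\qquad\tr(ac^2)=\tau y-x.
\end{equation}

\emph{Step 1: construction of $W$.} Apply Lemma \ref{generic} to $F(x,x',a)=\Delta(ax)$ with $F_0=1$, and average over $a\in A$. We obtain $A_0\subseteq A^2$ with $|A_0|\geq|A|/2$ and $\delta(\Delta(a))=o(n)$ on $A_0$. Let $X_0=\tr(A_0)$.

Apply Lemma \ref{pairs} with $A'=A_0$ and $b=1$, and fix a suitable index. By (\ref{identity}), there are at least $p^{2\alpha/3-o(n)}$ pairs $(x,y)\in X_0\times X(s)$ with $\tau x-y\in X(s)$. Let $r_0(u)$ and $r(u)$ count the representations of $u$ as a difference of two elements of $X_0$ and of $X(s)$ respectively. Two applications of Cauchy-Schwarz give
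\[
p^{\alpha-o(n)}\leq\sum_ur_0(u)r(\tau u)\leq\Big(\sum_ur_0(u)^2\Big)^{1/2}\big(p^{\delta(\tau)}|X(s)|^3\big)^{1/2}.
\]
So $X_0$ has additive energy at least $p^{\alpha-o(n)}$, and size at most $p^{\alpha/3+o(n)}$. By the Balog-Szemer\'edi-Gowers Theorem \cite[Section 2.5]{TaoVu}, it has a subset of size $p^{\alpha/3+o(n)}$ with doubling constant $p^{o(n)}$. Theorem \ref{tools} (i) now gives a subspace $W$ satisfying (i), and a coset $x_0+W$ containing $p^{\alpha/3-o(n)}$ elements of $X_0$.

Let $A'\subseteq A^4$ consist of the $A$-conjugates of those elements of $A_0$ whose trace lies in $x_0+W$. By Lemma \ref{centralisers}, $|A'|\geq p^{\alpha-o(n)}$. From now on we apply Lemma \ref{pairs} to this set $A'$, and write $X=X(s)$ for the resulting $s$.

\emph{Step 2: suitable indices.} Let $j$ be suitable for $b\in A^{17}$, with $c$ and $A''$ as in Lemma \ref{pairs}, and let $\tau=\tr(c)$. Note that $\dim\tau W=\alpha/3+o(n)$. We claim:
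\begin{itemize}
\item[(a)] there are $p^{o(n)}$ cosets of $\tau W$ whose union contains $\tr(ac)$ for at least $\frac45|A'|$ elements $a\in A''$;
\item[(b)] $N(\chi(c))=o(n)$.
\end{itemize}
Call $y\in X$ \emph{popular} if $y=\tr(ac)$ for at least $|A'|/(10|X|)$ elements $a\in A''$. Popular values account for at least $\frac45|A'|$ elements. By Lemma \ref{pairs} (ii), a popular $y$ occurs together with at least $p^{\alpha/3-o(n)}$ values of $x=\tr(a)\in x_0+W$. As $\delta(\tau)=o(n)$, the first identity in (\ref{identity}) shows that the coset $\tau x_0-y+\tau W$ contains at least $p^{\alpha/3-o(n)}$ elements of $X$. Only $p^{o(n)}$ cosets of $\tau W$ can do so, which proves (a).

By (a) and Lemma \ref{pairs} (ii), some product $(x_0+W)\times(y_0+\tau W)$ contains at least $p^{2\alpha/3-o(n)}$ of the pairs $(\tr(a),\tr(ac))$ with $a\in A''$. By the second identity in (\ref{identity}), the affine map $(x,y)\mapsto\tau y-x$ sends these pairs into $X$. Its non-empty fibres on the product have size $|W||\tau W|/|W+\tau^2W|$. Hence
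\[
p^{2\alpha/3-o(n)}\leq\frac{|X|\,|W|^2}{|W+\tau^2W|}.
\]
So $\dim(W+\tau^2W)\leq\alpha/3+o(n)$, which proves (b).

\emph{Step 3: proof of (ii).} Any $M$ of the pairs $(\sigma_j,\sigma'_j)$ impose independent conditions on $\mathcal{P}\otimes L$. So any $M$ of the $\sigma_j$ span $\M_2(L)$. Since $\Ad$ is absolutely irreducible, their images under $\Ad$ also span $\M_3(L)$.

Among the $\sigma_j$ with $j$ suitable for $1$, choose $u_1,\dots,u_9$ whose images under $\Ad$ form a basis. Among those with $j$ suitable for $b$ and for every $u_i$, choose $v_1,\dots,v_9$ in the same way. Write $1=\sum_kc_k\Ad(v_k)$ with $c_k\in L$. Then
\[
\chi(u_i)=\sum_kc_k\chi(u_iv_k),\qquad\chi(b)=\sum_kc_k\chi(bv_k).
\]
The determinant $D_1=\det(\chi(u_iv_k))\in R$ is non-zero, because the trace form on $\M_3(L)$ is non-degenerate. It has height $o(n)$. By Cramer's rule, $D_1$ and $D_1\chi(b)$ are fixed integer polynomials in the $\chi(u_i)$, $\chi(u_iv_k)$ and $\chi(bv_k)$. By (b), $N=o(n)$ on all of these. Now (ii) follows from (\ref{ring}) and (\ref{divide}).

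\emph{Step 4: proof of (iii).} Choose four indices suitable for $1$ such that the corresponding $\sigma_j$ form a basis of $\M_2(L)$. By (a), for at least $\frac15|A'|$ elements $a\in A'$, the vector of the four traces $\tr(a\sigma_j)$ modulo $\fc$ lies in a fixed set of size $p^{o(n)}|W_\fc|^4$. The linear map taking a matrix to this vector has non-zero determinant in $\cO$, of height $o(n)$. So its kernel on $\M_2(\cO/\fc\cO)$ has size $p^{o(n)}$. Therefore at least $p^{\alpha-o(n)}|W_\fc|^{-4}$ elements of $A'$ have the same reduction modulo $\fc$. Multiply them by representatives in $A$ of the elements of $\pi_\fc(A)$. The products are distinct elements of $A^5$, so
\[
|\pi_\fc(A)|\leq p^{o(n)}|W_\fc|^4.
\]
On the other hand, non-zero elements of $\fc\cO$ have height at least $\deg\fc$. So $\pi_\fc$ is injective on $S^{2l}$ for $l=\lfloor\gamma\deg\fc\rfloor$, where $\gamma>0$ is a small constant. By Corollary \ref{lifts}, $|\pi_\fc(A)|\geq p^{-E}\theta^{-2l}$. Comparing the two bounds gives (iii).
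\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
Let $W$ be as in Proposition \ref{subspace}. Choose $E'=o(n)$ which exceeds $E$, the bound in Proposition \ref{subspace} (ii), and the logarithm of the number of ideals containing $\fa$. Put $l=\lceil\sqrt{E'n}\rceil$, so that $E'=o(l)$ and $l=o(n)$. Let $B=B(l)$ and $T=\chi(B^{17})$. Then $N=o(l)$ on $T$, and $T\subseteq\cL(ClD_\infty)$ for a constant integer $C$. By Corollary \ref{lifts}, $\log|B|\gg l$, and $\langle B\rangle$ is non-elementary with trace field $K$.

We check hypothesis (ii) of Proposition \ref{sumproduct}. The spans of the sets $\Ad(B^k)$ increase strictly until they reach $\M_3(L)$. So there are $g_1=1,g_2,\dots,g_9\in B^8$ whose images form a basis. An element $b\in B$ is determined up to sign by the nine values $\chi(bg_i)\in T$. Hence $|B|\leq2|T|^9$, and $\log|T|\gg l$.

Let $K'$ be the field generated by $T$. It contains all $\chi(g_ig_j)$ and $\chi(bg_ig_j)$ for $b\in B$. So the $K'$-span of the $\Ad(g_i)$ is stable under left multiplication by $\Ad(B)$, and therefore contains $\Ad\langle B\rangle$. Taking traces gives $K'=K$.

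Proposition \ref{sumproduct}, with $Cl$ in place of $l$, now shows that $N=o(n)$ on $R$. Choose $x\in R/\fa$ and $w\in W$ uniformly and independently. The probability that $xw\in W$ is the average of $p^{-N(x)}$, so it is at least $p^{-o(n)}$. For fixed $w$, the product $xw$ is uniform on the ideal $I$ generated by $w$. Hence
\[
p^{-o(n)}\leq\sum_I\frac{|I\cap W|}{|W|}\cdot\frac{|I\cap W|}{|I|},
\]
where $I$ runs over the $p^{o(n)}$ ideals of $R/\fa$. For some $I=\fc/\fa$, both ratios are at least $p^{-o(n)}$. The first gives $\dim W_\fc=o(n)$, so $\deg\fc=o(n)$ by Proposition \ref{subspace} (iii). The second then gives $\dim W\geq n-o(n)$. By Proposition \ref{subspace} (i), $\alpha\geq3n-o(n)$.
\end{proof}

\section{Non-Concentration Results}\label{sieve}

\subsection{A Sieve with Exponential Decay}

Now let $\cO=\F_p[t]$, let $S$ be as in Theorem \ref{squares}, and let $\Gamma=\langle S\rangle$. With Theorem \ref{main} available, we can use the second moment sieve of Lubotzky and Meiri \cite{LuMe}, as proposed in \cite{Bra}.

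\begin{propn}\label{bigsieve}
Let $X\subseteq SL_2(\F_p[t])$ and $\gamma<1$. Suppose that $|\pi_f(X)|\leq\gamma|SL_2(\F_p[t]/(f))|$ for all irreducible $f$ of large degree. Then $\mu_S^{(l)}(X)\leq C_1e^{-C_2l}$ for some $C_1,C_2>0$ and all $l$.
\end{propn}

\begin{proof}
Let $K$, $R$ and $\cM$ be attached to $\Gamma_1$ as in Section \ref{reduction}. Let $n$ be a large prime, let $f$ be monic irreducible of degree $n$, and put $\fp=(f)\cap R$. The degree of $\cO/(f)$ over $R/\fp$ divides $n$ and is at most $[L:K]$, so these fields are equal. For large $n$ the prime $\fp$ is good, and $\cM$ spans $\M_2(\cO/(f))$. Hence $G_\fp$ maps onto $SL_2(\cO/(f))$.

Choose one such $f$ over each prime $\fp$ which arises. This gives a set $\mathcal{F}$ with $|\mathcal{F}|\gg p^n/n$. By Theorem \ref{pink}, for distinct $f,f'\in\mathcal{F}$,
\[
\pi_{ff'}(\Gamma)=SL_2(\cO/(f))\times SL_2(\cO/(f')).
\]
This group is perfect, so its Cayley graphs are not bipartite. By Theorem \ref{main}, (\ref{mixing}) holds for it with $\epsilon$ independent of $n$, $f$ and $f'$.

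Let $Y_f$ be the indicator function of $\{g:\pi_f(g)\notin\pi_f(X)\}$, and let $\beta_f\geq1-\gamma$ be its mean on $SL_2(\cO/(f))$. For $f\neq f'$, the function $(Y_f-\beta_f)(Y_{f'}-\beta_{f'})$ has mean zero on $\pi_{ff'}(\Gamma)$. Its integral against $\mu_S^{(l)}$ is therefore at most $p^{6n}(1-\epsilon)^l$. All the $Y_f$ vanish on $X$, so Markov's inequality for $\big(\sum_f(Y_f-\beta_f)\big)^2$ gives
\[
\mu_S^{(l)}(X)\leq(1-\gamma)^{-2}\big(|\mathcal{F}|^{-1}+p^{6n}(1-\epsilon)^l\big).
\]
For large $l$, take $n$ to be a prime between $cl$ and $2cl$, with $c>0$ small.
\end{proof}

\subsection{Squares are Exponentially Rare}

\begin{proof}[Proof of Theorem \ref{squares}]
If $g=h^2$ then $\tr(g)+2=\tr(h)^2$. So the squares in $SL_2(\F_q)$ have at most $(q+1)/2$ distinct traces. Each trace is taken by at most $q^2+q$ elements. The squares therefore make up a proportion at most $\frac12+O(1/q)$ of $SL_2(\F_q)$, and Proposition \ref{bigsieve} applies with $\gamma=\frac34$.
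\end{proof}

\end{document}
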